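# The size of constant-factor approximations to the Vietoris–Rips filtration

Claude

*Autonomous unpublished manuscript*

**Abstract.** How large must a constant-factor approximation to the Vietoris–Rips filtration of an arbitrary $n$-point metric space be? McCabe proved that exponential size is necessary for factors below $\sqrt2$. For larger constant factors, the known lower bounds were subquadratic. We prove that every $n$-point metric space has a $\sqrt2$-approximation of size $\exp(O(\log^4 n))$, and that no constant factor can be achieved with polynomial size. The lower bound counts long bars, so it also applies to any method that outputs an approximate barcode over $\mathbb F_p$.

## 1. Introduction

For a finite metric space $X$, let $V_r(X)$ be the simplicial complex of nonempty subsets of diameter at most $r$. These complexes form the Vietoris–Rips filtration $V(X)$.

Two diagrams of spaces $F,G$ indexed by $[0,\infty)$ are *$c$-interleaved* if there are natural maps $F_r\to G_{cr}$ and $G_r\to F_{cr}$ whose composites are the structure maps. Following [LM, M], a diagram $F$ of finite simplicial complexes is a *$c$-approximation* to $V(X)$ if the two become $c$-interleaved after each is changed by a zigzag of natural objectwise homotopy equivalences.

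The *size* of a filtration is its number of simplices. For general diagrams we use the size defined in [LM]. We need only that it is at least the number of simplices of each $F_r$. Let $S_c(n)$ be the maximum, over $n$-point metric spaces $X$, of the least size of a $c$-approximation to $V(X)$.

### Previous results

- Sheehy [S] constructed linear-size $(1+\varepsilon)$-approximations for spaces of bounded doubling dimension.
- For arbitrary metric spaces, Choudhary, Kerber and Raghvendra [CKR] obtained polynomial size at each scale, with a polylogarithmic approximation factor. They also proved an $n^{\Omega(\log\log n)}$ lower bound for Euclidean Čech filtrations, with a factor tending to $1$. They noted that their method does not extend to Rips filtrations.
- McCabe [M] proved $S_c(n)\ge 2^{n/3}$ for $c<\sqrt2$ and infinitely many $n$. For every fixed $c$ he proved a superlinear bound, for example $\Omega(n^{4/3})$ when $c<\sqrt3$. The superlinear bounds come from graphs of high girth and stay below $n^2$.

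These results leave open whether some constant factor admits polynomial size. In the other direction, I know of no published subexponential upper bound for any constant factor.

### New results

**Theorem A.** Every metric space $X$ with $n\ge2$ points has a $\sqrt2$-approximation to $V(X)$ that is a simplicial filtration with vertices in $X$, of dimension $O(\log^4 n)$ and size $\exp(O(\log^4 n))$. It can be constructed in expected time $\exp(O(\log^4 n))$.

**Theorem B.** There is an absolute constant $\kappa$ with the following property. Let $p$ be a prime, and let $R,j,n$ be positive integers with
$$(4p)^{\kappa R}\le j\le\sqrt{\ln n}.$$
Then there is an $n$-point metric space whose degree-$j$ Rips barcode over $\mathbb F_p$ has at least
$$n^{\,j^{1/(\kappa R)}/(14pR)}$$
bars containing $[1,R]$.

**Corollary C.**

1. There is an absolute $\delta>0$ such that, for every fixed $c\ge\sqrt2$,
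$$\exp\!\big(\Omega_c((\log n)^{1+\delta/c^2})\big)\le S_c(n)\le\exp\!\big(O(\log^4 n)\big).$$
2. For all constants $c\ge1$ and $a$, there is a fixed $j$ such that, for all large $n$, some $n$-point space forces every $c$-approximation to have more than $n^a$ simplices of dimension $j$.
3. If $S_{c(n)}(n)=n^{O(1)}$, then $c(n)=\Omega\big(\sqrt{\log\log n/\log\log\log n}\big)$.

Together with [M], this shows that $\sqrt2$ is exactly the factor at which the size drops from exponential to quasi-polynomial. The size is not polynomial at any constant factor.

### Method

In Lemma 1 we use a simple case of the principle behind the sub-barcode theory of Chubet, Gardner and Sheehy [CGS]: a barcode that cannot be computed directly can still be controlled by factoring a map through its persistence module.

For Theorem A we trap a filtration between lower and upper bounds and then discretize by a Delaunay complex, which resembles their scheme. Since $X$ has no Euclidean structure, we build the Delaunay complex in the convex hull of the indicator functions of its balls.

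For Theorem B we never determine the homology of the Rips complex. We map many cycles into it at scale $1$. At scale $R$, we map finite covers of it to a small space that tells those cycles apart. This certifies a large sub-barcode.

## 2. Factorizations and long bars

We identify a complex with its geometric realization. Its points are the probability measures supported on its simplices.

The sub-barcode theorem [CGS] concerns homomorphisms of pointwise finite-dimensional persistence modules. It says that if $g=\varphi_2f\varphi_1$, then the bars of $\operatorname{im}g$ can be matched injectively to bars of $\operatorname{im}f$ that contain them. We need the following simple case. Part (b) is essentially [M, Lemma 3.1].

**Lemma 1.** Fix a coefficient field and a degree $j$.

(a) If a composite $B\to V_1(X)\hookrightarrow V_R(X)$ has rank at least $N$ on $H^j$, then at least $N$ bars of $V(X)$ contain $[1,R]$.

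(b) If $N$ bars of $V(X)$ contain $[1,c^2]$, then every $c$-approximation $F$ has at least $N$ bars containing $c$. In particular, $F_c$ has at least $N$ simplices of dimension $j$.

*Proof.* The number of bars containing $[1,R]$ is the rank of $H_j(V_1(X))\to H_j(V_R(X))$. This proves (a).

For (b), the homomorphism $H_j(V_{r/c}(X))\to H_j(V_{cr}(X))$ factors through $H_j(F_r)$. Its image has at least $N$ bars containing $r=c$. Apply the sub-barcode theorem. ∎

## 3. The upper bound

Let $|X|=n\ge2$, and let $B(v,s)$ denote a closed ball. Put
$$P_r=\operatorname{conv}\{\mathbf 1_{B(v,s)}:v\in X,\ 0\le s\le r\}\subset[0,1]^X,\qquad P=\bigcup_rP_r.$$
There are at most $n^2$ distinct balls. Two events of probability greater than $1/2$ must intersect, so
$$h\in P_r,\quad h(x)>\tfrac12,\quad h(y)>\tfrac12\quad\Longrightarrow\quad \operatorname{dist}(x,y)\le2r.\tag{1}$$

Set
$$\beta=8\ln(4n),\qquad \eta=\frac1{3\beta},\qquad L=\Big\lceil\frac{\ln(4n)}{2\eta^2}\Big\rceil,\qquad d=d(n)=\lceil6L\ln n+5\rceil.$$
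Then $L=O(\log^3n)$ and $d=O(\log^4n)$. Given weights $\xi\in\mathbb R^X$, define
$$\operatorname{Top}_\epsilon(h)=\{x:h(x)+\xi_x\ge\max(h+\xi)-\epsilon\}.$$

The next lemma combines Maurey's sampling argument, as used in [LMM], with the exponential-shift estimate of Miller, Peng, Vladu and Xu [MPVX].

**Lemma 2.** Let the $\xi_x$ be independent exponential variables of rate $\beta$. With probability at least $1/2$, both of the following hold.

- $\xi\in[0,1/8]^X$.
- There is a family of at most $n^{2L}$ sets, each of size at most $d$, such that every $\operatorname{Top}_\eta(h)$ with $h\in P$ lies in one of them.

*Proof.* The first assertion fails with probability at most $ne^{-\beta/8}=1/4$.

Let $\mathcal N$ be the set of averages of $L$ indicator functions of balls, so $|\mathcal N|\le n^{2L}$. Given $h\in P$, sample $L$ balls from a distribution whose mean indicator is $h$. By Hoeffding's inequality, their average $h'$ satisfies $\|h-h'\|_\infty\le\eta$ except with probability at most $2ne^{-2L\eta^2}\le1/2$. Hence some $h'\in\mathcal N$ satisfies this bound, and then
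$$\operatorname{Top}_\eta(h)\subseteq\operatorname{Top}_{3\eta}(h').$$

It remains to bound $|\operatorname{Top}_{3\eta}(h')|$ for $h'\in\mathcal N$. We may assume $n>d$. Condition on the set $I$ of indices of the $d$ largest scores $h'(x)+\xi_x$, and on all the other scores. Let $M$ be the largest of those other scores.

By memorylessness, the scores in $I$ are conditionally independent. The score of $x\in I$ is $\max(M,h'(x))$ plus an exponential variable of rate $\beta$. If $|\operatorname{Top}_{3\eta}(h')|>d$, then all these scores are at most $M+3\eta$. This has probability at most
$$(1-e^{-3\beta\eta})^d=(1-e^{-1})^d\le e^{-d/3}.$$
Since $n^{2L}e^{-d/3}\le1/4$, a union bound finishes the proof. ∎

**Proof of Theorem A.** Fix $\xi$ as in Lemma 2. Define convex polytopes, possibly empty, by
$$C_x(r)=\{h\in P_r:h(x)+\xi_x\ge3/4\},\qquad W_x(r)=\{h\in C_x(r):x\in\operatorname{Top}_0(h)\}.$$
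Let $K_r$ be the nerve of $(C_x(r))_{x\in X}$, and let $D_r$ be the nerve of $(W_x(r))_{x\in X}$. Both increase with $r$, and $D_r\subseteq K_r$.

*Equivalence.* The two families have the same union: if $h\in C_x(r)$, then $h\in W_y(r)$ for any maximizer $y$ of $h+\xi$. For finite covers by compact convex sets, the nerve theorem is natural with respect to inclusions of covers [BKRR]. Hence $D_r\hookrightarrow K_r$ is a homotopy equivalence. This is the usual comparison between alpha and Čech complexes.

*Interleaving.* We claim that
$$V_r(X)\subseteq K_r\subseteq V_{2r}(X).\tag{2}$$
If $\sigma\in V_r(X)$ and $v\in\sigma$, then $\mathbf 1_{B(v,r)}\in C_x(r)$ for every $x\in\sigma$. This gives the first inclusion. If $h\in C_x(r)$, then $h(x)\ge5/8$, so (1) gives the second.

By (2), the filtration $r\mapsto K_{r/\sqrt2}$ is $\sqrt2$-interleaved with $V(X)$. Therefore $r\mapsto D_{r/\sqrt2}$ is a $\sqrt2$-approximation.

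*Size.* Every simplex of every $D_r$ lies in $\operatorname{Top}_0(h)$ for some $h\in P$. By Lemma 2, it has at most $d$ vertices, and there are at most $n^{2L}2^d=\exp(O(\log^4n))$ simplices in total.

*Construction.* Round each $\xi_x$ down to a multiple of $1/\lceil1/\eta\rceil$. Exact ties for the rounded weights lie in $\operatorname{Top}_\eta$ for the original weights, so the size bound persists.

Membership $\sigma\in D_r$ is a linear feasibility problem of polynomial size, and only $n^2$ values of $r$ matter. Enumerate the simplices by adding one vertex at a time. Restart if a weight exceeds $1/8$ or the size bound is exceeded. Each trial succeeds with probability at least $1/2$. ∎

The lower bound uses an equivariant consequence of Lemma 2. Related low-dimensional factorizations, for free involutions and Postnikov maps, were obtained through Morse theory by Frick et al. [FHMNV].

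**Lemma 3.** Let a group $\Gamma$ of order $k$ act by isometries on a finite metric space $Z$ with $|Z|\ge2$, and put $d=d(|Z|)$. For each $r$ there is a continuous equivariant map
$$\rho:V_r(Z)\to V_{2r}(Z)$$
such that, for every $\mu$, we have $|\operatorname{supp}\rho(\mu)|\le kd$, and $\operatorname{supp}\mu\cup\operatorname{supp}\rho(\mu)$ is a simplex of $V_{2r}(Z)$.

*Proof.* Fix $\xi$ as in Lemma 2, applied to $Z$. Put $h_\mu=\sum_v\mu(v)\mathbf 1_{B(v,r)}\in P_r$. This function equals $1$ on $\operatorname{supp}\mu$. Let $\rho_0(\mu)$ be the probability measure proportional to
$$x\longmapsto\big(h_\mu(x)+\xi_x-\max(h_\mu+\xi)+\eta\big)_+.$$
It depends continuously on $\mu$. Its support has at most $d$ points, and at each of them $h_\mu>7/8-\eta>1/2$. Set
$$\rho(\mu)=\frac1k\sum_{g\in\Gamma}g^{-1}\rho_0(g\mu).$$
Since $h_{g\mu}(gx)=h_\mu(x)$, both $\mu$ and $\rho(\mu)$ are supported in $\{h_\mu>1/2\}$. By (1), this set is a simplex of $V_{2r}(Z)$. ∎

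## 4. A small space with detecting classes

In Sections 4 and 5, fix a prime $p$, an integer $R\ge1$, and a power $m\ge4$ of $p$. Choose $q\in\{2,3\}$ different from $p$. Put
$$\ell=2R+1,\qquad \Gamma=(\mathbb F_m^{8\ell},+),\qquad k=|\Gamma|=m^{8\ell}.$$
Thus $\Gamma$ is an elementary abelian $p$-group. It acts on functions on $\Gamma$, including partially defined functions, by $(g*\varphi)(u)=\varphi(u-g)$.

Cohomology has coefficients in $\mathbb F_p$, and $H_\Gamma^*$ denotes Borel equivariant cohomology.

In our graphs, every vertex counts as adjacent to itself. A graph is given its path metric truncated at $4R$. The truncation keeps distances finite and does not affect the scales we use.

### 4.1 Windows

**Lemma 4.** There is a set $A\subseteq\Gamma$ with the following properties.

1. $|A|\le(\ell+2)k/m$.
2. $A$ contains each hyperplane $\{u:u_i=0\}$ with $1\le i\le\ell$.
3. Every intersection of $\ell$ translates of $A$ meets every coset of every subgroup of index at most $m^{4\ell}$.

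*Proof.* Let $A$ be the union of the $\ell$ hyperplanes and a random set $A'$ that contains each element independently with probability $1/m$. By Markov's inequality, property 1 fails with probability at most $1/2$.

Fix $\gamma^1,\dots,\gamma^\ell\in\Gamma$ and a coset $C$ as in property 3, so $|C|\ge m^{4\ell}$. Consider the sets $\{u-\gamma^1,\dots,u-\gamma^\ell\}$ for $u\in C$. Each meets at most $\ell^2$ of them, including itself. We can therefore select at least $m^{4\ell}/\ell^2$ that are pairwise disjoint.

Each selected set lies in $A'$ with probability at least $m^{-\ell}$, independently of the others. So $C$ misses $\bigcap_i(\gamma^i+A)$ with probability at most $\exp(-m^{3\ell}/\ell^2)$.

Put $\lambda=\ell\log_2m\ge2\ell\ge6$. Every subgroup is generated by at most $\log_2k=8\lambda$ elements. The number of choices of the translates and the coset is therefore at most
$$k^{\ell+1+8\lambda}\le2^{72\lambda^2}\le e^{50\lambda^2}.$$
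On the other hand,
$$m^{3\ell}/\ell^2\ge4\cdot8^\lambda/\lambda^2\ge50\lambda^2+1.$$
So property 3 fails with probability at most $1/e$. Since $1/2+1/e<1$, a suitable $A$ exists. ∎

Define a graph $Z$ as follows. Its vertices are the pairs $(\gamma,\varphi)$ with $\gamma\in\Gamma$ and $\varphi:\gamma+A\to\mathbb F_q$. Two vertices are adjacent if their functions agree wherever both are defined. The group acts by $g(\gamma,\varphi)=(\gamma+g,g*\varphi)$.

A walk of length at most $2R$ has at most $\ell$ vertices. This gives the following fact.

> **(∗)** If two vertices of $Z$ are at distance at most $2R$, their functions are both defined, and are equal, on some intersection of $\ell$ translates of $A$.

Each function $\varphi\in\mathbb F_q^\Gamma$ determines a point
$$\mu_\varphi=\frac1k\sum_{\gamma\in\Gamma}[\gamma,\varphi|_{\gamma+A}]\in V_1(Z).$$
The assignment $\varphi\mapsto\mu_\varphi$ is injective and equivariant. So $\mu_\varphi$ is fixed by $\Gamma$ exactly when $\varphi$ is constant. Write $\mu_a$ for the point given by the constant $a\in\mathbb F_q$.

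### 4.2 Separating the fixed points

**Lemma 5.** There is a locally constant function
$$\operatorname{col}:V_{2R}(Z)^\Gamma\to\mathbb F_q$$
with $\operatorname{col}(\mu_a)=a$ for every $a$.

*Proof.* Call a coset $C$ a *witness* for a vertex $(\gamma,\varphi)$ if its subgroup has index at most $m^{2\ell}$, if $C\subseteq\gamma+A$, and if $\varphi$ is constant on $C$. That constant is the *value* of the witness.

Let $\mu$ be a fixed point. Its support $\sigma$ is $\Gamma$-invariant and has diameter at most $2R$.

*Every vertex $z=(\gamma,\varphi)$ of $\sigma$ has a witness.* Let
$$U=\{u:u_1=\dots=u_\ell=0\},$$
a subgroup of index $m^\ell$. For $g\in U$, apply (∗) to $z$ and $gz$. It shows that $\varphi=g*\varphi$ on some intersection $\bigcap_i(\gamma^i+A)$. By Lemma 4(2), this intersection contains the $U$-coset
$$\{u:u_i=\gamma^i_i\text{ for all }i\le\ell\}.$$
Thus $g$ is a period of the restriction of $\varphi$ to some $U$-coset contained in its domain.

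The periods of each such restriction form a subgroup of $U$. There are at most $m^\ell$ of these subgroups, and they cover $U$. So one of them has at least $|U|/m^\ell=k/m^{2\ell}$ elements. A coset of that subgroup inside the corresponding $U$-coset is a witness.

*All witnesses of all vertices of $\sigma$ have the same value.* Let $C,C'$ be witnesses for $z,z'\in\sigma$, where $z=z'$ is allowed. Choose $g$ such that $C\cap(C'+g)$ is nonempty. This intersection is a coset of a subgroup of index at most $m^{4\ell}$.

The coset $C'+g$ is a witness for $gz'\in\sigma$, with the same value as $C'$. By (∗) and Lemma 4(3), the functions of $z$ and $gz'$ agree at some point of $C\cap(C'+g)$. So the two values are equal.

Let $\operatorname{col}(\mu)$ be this common value. Every point sufficiently close to $\mu$ has support containing $\sigma$, so $\operatorname{col}$ is locally constant. Clearly $\operatorname{col}(\mu_a)=a$. ∎

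### 4.3 From fixed points to cohomology

The next proof is the Borel–Quillen localization argument [Q], with the degree controlled by Lemma 3.

**Lemma 6.** There is an absolute constant $C_0\ge1$ such that the following holds for every $j\ge C_0k^6$. There are a nonzero class $\varepsilon\in H^j(B\Gamma)$ and classes
$$\alpha_a\in H^j_\Gamma(V_R(Z))\qquad(a\in\mathbb F_q)$$
such that the restriction of $\alpha_a$ to the orbit $\Gamma\mu_\varphi$ is $\varepsilon$ if $\varphi$ is the constant $a$, and is zero otherwise.

*Proof.* The ring $H^*(B\Gamma)$ is nonzero in every degree. It is a free module over the polynomial subring generated by the Bocksteins of a basis of $H^1(B\Gamma)=\operatorname{Hom}(\Gamma,\mathbb F_p)$.

Let $e$ be the product of the Bocksteins of all nonzero elements of $H^1(B\Gamma)$. It has degree $2(k-1)$ and is not a zero divisor. It restricts to zero on every proper subgroup, because some nonzero homomorphism $\Gamma\to\mathbb F_p$ vanishes on that subgroup.

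Since $|Z|\le k3^k$, we have $d=d(|Z|)=O(k^4)$. Lemma 3 gives an equivariant map $\rho:V_R(Z)\to Y$, where $Y$ is the $(kd-1)$-skeleton of $V_{2R}(Z)$. The segment from $\mu_a$ to $\rho(\mu_a)$ lies in $V_{2R}(Z)^\Gamma$. Hence $\operatorname{col}(\rho(\mu_a))=a$.

After barycentric subdivision, $Y$ is a $\Gamma$-CW complex. Filter the pair $(Y,Y^\Gamma)$ by skeleta. There are at most $kd$ layers. The equivariant cohomology of each layer is a sum of shifted modules $H^*(B\Lambda)$ for proper subgroups $\Lambda$, so it is annihilated by $e$. The long exact sequences of the filtration then give
$$e^{kd}\,H_\Gamma^*(Y,Y^\Gamma)=0.$$

Let $\theta_a\in H^0_\Gamma(Y^\Gamma)$ be the indicator function of $\{\operatorname{col}=a\}$. The connecting map of the pair commutes with multiplication by $e$, so it sends $e^{kd}\theta_a$ to zero. Therefore $e^{kd}\theta_a$ extends to a class $\alpha'_a\in H_\Gamma^*(Y)$.

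Choose $C_0$ so that $2(k-1)(kd+1)\le C_0k^6$. Take a nonzero class $w\in H^*(B\Gamma)$ of degree $j-2(k-1)(kd+1)$, and put
$$\varepsilon=we^{kd+1},\qquad \alpha_a=we\,\rho^*\alpha'_a.$$
The restrictions at the constant functions are as claimed. A nonconstant $\varphi$ has a proper stabilizer, so the factor $e$ vanishes on its orbit. ∎

## 5. A metric space with many long bars

The points of our space will be partial views of a long string. Each view reveals only an $O(R/m)$ fraction of the string, so there are far fewer points than strings. Every string will nevertheless contribute an independent long bar.

We first record a covering lemma.

**Lemma 7.** Let a finite group $\Lambda$ act on a graph $G$, with $\operatorname{dist}(x,gx)>3R$ for every vertex $x$ and every nonidentity $g$. Let $G/\Lambda$ be the graph of orbits, where two orbits are adjacent if they have adjacent representatives. For $1\le r\le R$, the group acts freely on $V_r(G)$, and
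$$V_r(G)/\Lambda=V_r(G/\Lambda).$$

*Proof.* Every simplex of $V_r(G)$ projects injectively to a simplex of $V_r(G/\Lambda)$.

Conversely, let $\sigma$ be a simplex of $V_r(G/\Lambda)$, and fix a lift $x$ of one of its vertices. Walks lift, so each vertex of $\sigma$ has a lift within distance $r$ of $x$. This lift is unique, since two such lifts would be within $2r$ of each other.

Let $y,y'$ be two of the chosen lifts. Some translate of $y'$ lies within $r$ of $y$. It is then within $3r$ of $y'$, so it equals $y'$. Thus the chosen lifts form a simplex, and it is the only lift of $\sigma$ through $x$. The preimage of $\sigma$ therefore consists of disjoint copies of $\sigma$, permuted freely and transitively by $\Lambda$. ∎

### 5.1 The parameter space

Fix integers $j\ge C_0k^6$ and $b\ge4Rm$, and put $T=jm$. Let $\Delta(\Gamma)$ be the simplex of probability vectors indexed by $\Gamma$. Let $E$ be the $j$-skeleton of the polytope $\Delta(\Gamma)^T$:
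$$E=\Big\{t=(t_1,\dots,t_T):\sum_i(|\operatorname{supp}t_i|-1)\le j\Big\}.$$
The group $\Gamma$ acts diagonally by translation. Since $T>j$, some $t_i$ is a vertex of $\Delta(\Gamma)$. Hence
$$\|t-gt\|_\infty=1\qquad(t\in E,\ g\ne0).\tag{3}$$
In particular, the action is free.

As the $j$-skeleton of a contractible complex, $E$ is $(j-1)$-connected. By the Serre spectral sequence, the map
$$H^j(B\Gamma)\to H_\Gamma^j(E)=H^j(E/\Gamma)$$
is injective. Let $\varepsilon_E\ne0$ be the image of $\varepsilon$.

Put $\nu=12R$. Let $Q$ be the set of points of $E$ whose coordinates are all multiples of $1/\nu$. By rounding within a face, every point of $E$ lies at sup-distance less than $1/\nu$ from $Q$.

For $t\in Q$ and $i\in[T]=\{1,\dots,T\}$, choose an element $\tau_i(t)\in\Gamma$ at which $t_i$ is largest. The action is free, so we can make these choices with
$$\tau_i(gt)=\tau_i(t)+g.$$
Call $i$ *moving at $t$* if $\max t_i\le3/4$. At most $j$ indices are moving at any $t$.

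### 5.2 The metric space

A *string* is a function $s:[T]\times\Gamma\to\mathbb F_q^b$. The strings form a vector space $\Sigma$ with $|\Sigma|=q^{bjkm}$.

For $t\in Q$ and $\gamma\in\Gamma$, define the set of visible positions
$$S(t,\gamma)=\{(i,u): i\text{ is moving at }t,\ \text{or }u+\tau_i(t)\in\gamma+A\}.$$
It satisfies $S(gt,\gamma+g)=S(t,\gamma)$ and
$$|S(t,\gamma)|\le jk+T|A|\le jk(\ell+3).$$

Define a graph $G$ as follows.

- Its vertices are the triples $(t,\gamma,v)$ with $t\in Q$, $\gamma\in\Gamma$ and $v:S(t,\gamma)\to\mathbb F_q^b$.
- Two vertices $(t,\gamma,v)$ and $(t',\gamma',v')$ are adjacent if $\|t-t'\|_\infty\le1/\nu$ and $v,v'$ agree wherever both are defined.

The group acts by $g(t,\gamma,v)=(gt,\gamma+g,v)$. By (3), every nonidentity element moves every vertex by more than $3R$. Set
$$X=G/\Gamma.$$
Lemma 7 gives $H^*(V_R(X))=H_\Gamma^*(V_R(G))$.

Since $b\ge4Rm$, we have $|Q|\le(12R+1)^{Tk}\le2^{4RTk}\le q^{bjk}$. Consequently
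$$|X|=|G|/k\le q^{bjk(\ell+4)}.\tag{4}$$

**Proposition 8.** The degree-$j$ Rips barcode of $X$ over $\mathbb F_p$ has at least $q^{bjkm}$ bars containing $[1,R]$.

The proof occupies the next three subsections.

### 5.3 One map for each string

For $y\in E$, let $(\lambda_t(y))_{t\in Q}$ be the probability vector proportional to $(1/\nu-\|y-t\|_\infty)_+$. Two grid points with positive weight are at sup-distance less than $2/\nu$, and hence at most $1/\nu$.

Each string $s$ therefore defines a continuous equivariant map
$$\iota_s:E\to V_1(G),\qquad 
\iota_s(y)=\sum_{t\in Q}\sum_{\gamma\in\Gamma}\frac{\lambda_t(y)}k\,[t,\gamma,s|_{S(t,\gamma)}].$$
Passing to quotients gives a factorization
$$\coprod_{s\in\Sigma}E/\Gamma\longrightarrow V_1(X)\hookrightarrow V_R(X).\tag{5}$$
We will show that its rank on $H^j$ is at least $|\Sigma|$.

### 5.4 One covering for each linear functional

Fix $\chi\in\Sigma$, viewed as a linear functional through the dot product. For a string $s$, define $y_i(s)\in\mathbb F_q^\Gamma$ by
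$$y_i(s)(u)=\chi(i,u)\cdot s(i,u).$$
For $t\in Q$, define the *profile*
$$\Pi(t,s)=\sum_{i=1}^T\tau_i(t)*y_i(s)\in\mathbb F_q^\Gamma.$$
Three properties follow directly from the definitions.

- **(P1)** $\sum_u\Pi(t,s)(u)=\chi\cdot s$.
- **(P2)** $\Pi(gt,s)=g*\Pi(t,s)$.
- **(P3)** For fixed $t$ and $\gamma$, the restriction of $\Pi(t,s)$ to $\gamma+A$ depends only on $s|_{S(t,\gamma)}$.

We also need an observation about short walks.

> **(∗∗)** Suppose $\tau_i$ is not constant along a walk of length at most $3R$ in $G$. Then all positions in $\{i\}\times\Gamma$ are visible at every vertex of the walk, and their values are constant along it.

Indeed, the parameters $t$ along the walk are within $3R/\nu=1/4$ of one another. If one of them had $t_i(g)>3/4$, then all would have $t_i(g)>1/2$, and $\tau_i$ would be constantly $g$. So $i$ is moving throughout the walk, and adjacency preserves the values at its positions.

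For adjacent vertices $x=(t,\gamma,v)$ and $x'=(t',\gamma',v')$, choose a string $s$ extending both $v$ and $v'$. Put
$$\omega(x,x')=\Pi(t,s)-\Pi(t',s).$$
Only indices with $\tau_i(t)\ne\tau_i(t')$ contribute. By (∗∗), the result does not depend on the choice of $s$.

The function $\omega$ is antisymmetric. By (P2) it is equivariant, and by (P1) it takes values in
$$N=\Big\{h\in\mathbb F_q^\Gamma:\sum_uh(u)=0\Big\}.$$

Moreover, $\omega$ sums to zero around every closed walk of length at most $3R$. To see this, consider one index $i$ at a time. If $\tau_i$ is constant on the walk, then $i$ contributes nothing. Otherwise, (∗∗) shows that $y_i$ is the same on every edge, so its contributions telescope.

Let $\widetilde G$ be the graph on $G\times N$ in which $(x,h)$ and $(x',h')$ are adjacent when $x,x'$ are adjacent and
$$h'=h+\omega(x,x').$$
The group $N$ acts by adding to the second coordinate, with quotient $G$. By the preceding paragraph, its nonzero elements move every vertex by more than $3R$. Lemma 7 therefore gives a finite covering
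$$\pi:V_R(\widetilde G)\to V_R(G).$$
This covering is $\Gamma$-equivariant for the action $g(x,h)=(gx,g*h)$.

Define $f:\widetilde G\to Z$ by
$$f\big((t,\gamma,v),h\big)=\big(\gamma,\ (h+\Pi(t,s))|_{\gamma+A}\big),$$
where $s$ is any string extending $v$. This is well defined by (P3) and equivariant by (P2).

The map $f$ preserves adjacency. For adjacent vertices we may use the same string $s$, and then $h+\Pi(t,s)=h'+\Pi(t',s)$. So $f$ induces an equivariant simplicial map $V_R(\widetilde G)\to V_R(Z)$.

For $a\in\mathbb F_q$, define
$$\Omega_{\chi,a}=\operatorname{tr}_\pi(f^*\alpha_a)\in H_\Gamma^j(V_R(G))=H^j(V_R(X)).$$
Here $\operatorname{tr}_\pi$ is the transfer of the finite covering obtained by dividing $\pi$ by the free $\Gamma$-action. On cochains, the transfer sums over the lifts of a singular simplex. It therefore commutes with pullback of coverings and is additive over disjoint unions.

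### 5.5 Evaluating the classes

We claim that, for every string $s$,
$$\iota_s^*\Omega_{\chi,a}=
\begin{cases}\varepsilon_E&\text{if }\chi\cdot s=ka,\\0&\text{otherwise.}\end{cases}\tag{6}$$

The image of $\iota_s$ uses only vertices whose visible values agree with $s$. Over these vertices, the function
$$\varphi=h+\Pi(t,s)$$
is constant along edges of $\widetilde G$. By (P1), it identifies each fiber with
$$\Phi_s=\Big\{\varphi\in\mathbb F_q^\Gamma:\sum_u\varphi(u)=\chi\cdot s\Big\}.$$
Thus the pullback of $\pi$ along $\iota_s$ is the projection $E\times\Phi_s\to E$. By (P2), the group $\Gamma$ acts diagonally on this product.

By the formulas for $f$ and $\iota_s$, the induced map $E\times\Phi_s\to V_R(Z)$ is
$$(y,\varphi)\longmapsto\mu_\varphi.$$

Decompose $\Phi_s$ into $\Gamma$-orbits. By Lemma 6, the pullback of $\alpha_a$ vanishes on $E\times\Gamma\varphi$ unless $\varphi$ is the constant $a$. That constant belongs to $\Phi_s$ exactly when $ka=\chi\cdot s$. In that case, $E\times\{a\}\to E$ is a one-sheeted covering and contributes $\varepsilon_E$. This proves (6).

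Since $k$ is a power of $p$, it is invertible in $\mathbb F_q$. Let $\chi$ and $a$ vary. By (6), the image of (5) on $H^j$ contains every vector
$$\big(\mathbf 1[\chi\cdot s=a']\,\varepsilon_E\big)_{s\in\Sigma}\qquad(\chi\in\Sigma,\ a'\in\mathbb F_q).$$

These indicator functions span all functions $\Sigma\to\mathbb F_p$. Indeed, over $\overline{\mathbb F}_p$ their span contains every character of $\Sigma$. The characters form a basis because $p\nmid|\Sigma|$, and rank is unchanged by field extension.

Since $\varepsilon_E\ne0$, the map (5) has rank at least $|\Sigma|=q^{bjkm}$ on $H^j$. Lemma 1(a) now proves Proposition 8. ∎

## 6. Choice of parameters

**Proof of Theorem B.** Put $\kappa=144+\lceil\log_4C_0\rceil$. Let $m$ be the largest power of $p$ not exceeding $j^{1/(\kappa R)}$. Then
$$m>j^{1/(\kappa R)}/p\ge4.$$
Since $k=m^{16R+8}\le m^{24R}$, we have $C_0k^6\le m^{\kappa R}\le j$.

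Set
$$b=\Big\lfloor\frac{\log_qn}{jk(\ell+4)}\Big\rfloor.$$
We have $\ln n\ge j^2\ge jk^2$ and $\ell+4\le7R$. So the expression inside the floor is at least $k/(14R)\ge4Rm$. Hence $b\ge4Rm$, and Section 5 applies.

By (4), $|X|\le n$. Add isolated vertices to obtain exactly $n$ points. This does not change degree-$j$ homology at scales up to $R$.

The floor of a number that is at least $1$ is at least half of that number. Proposition 8 therefore gives at least
$$q^{bjkm}\ge n^{m/(2(\ell+4))}\ge n^{m/(14R)}\ge n^{\,j^{1/(\kappa R)}/(14pR)}$$
bars containing $[1,R]$. ∎

**Proof of Corollary C.** Take $p=2$ and $R=\lceil c^2\rceil\le2c^2$, and combine Theorem B with Lemma 1(b).

For part 1, take $j=\lfloor\sqrt{\ln n}\rfloor$. This gives
$$\ln S_c(n)=\Omega_c\big((\ln n)^{1+1/(2\kappa R)}\big),$$
so $\delta=1/(4\kappa)$ works. The upper bound is Theorem A.

For part 2, fix $j\ge8^{\kappa R}$ with $j^{1/(\kappa R)}>28Ra$.

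For part 3, suppose $S_{c(n)}(n)\le n^a$, and again take $j=\lfloor\sqrt{\ln n}\rfloor$. Either $j<8^{\kappa R}$, or Theorem B gives $j^{1/(\kappa R)}\le28Ra$. In both cases $\log\log n=O_a(R\log(2R))$. Since $R\le2c(n)^2$, the claim follows. ∎

**Intrinsic Čech filtrations.** Let $I_r(X)$ be the complex of nonempty subsets contained in some ball $B(v,r)$ with $v\in X$. The proof of (2) gives
$$V_r(X)\subseteq I_r(X)\subseteq K_r\subseteq V_{2r}(X)\subseteq I_{2r}(X).$$
So Theorem A holds for $I(X)$ with the same factor $\sqrt2$. Applying Theorem B with $2R$ in place of $R$ shows that Corollary C also holds for $I(X)$.

**What remains open.** We have not determined the exact power of $\log n$ in Corollary C(1). Theorem B counts bars in every positive characteristic but does not treat characteristic zero. Our lower-bound examples are general metric spaces, and we make no lower-bound claim for Euclidean point sets.
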